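\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Ex}{\operatorname{E}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Complemented subspaces of Besov spaces]{Besov spaces with a continuum of complemented subspaces that have no unconditional basis}
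\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$, $p\neq 2$. We prove that the Besov space $(\bigoplus_{n=1}^\infty\ell_p^n)_{\ell_2}$, and hence the matrix space $\ell_2(\ell_p)$, has a continuum of complemented subspaces, none of which embeds into another. This is in contrast with Odell's theorem that $\ell_p(\ell_2)$ has only four infinite-dimensional ones up to isomorphism. The subspaces can be built so that the Euclidean distortion of their $k$-dimensional subspaces tends to infinity at a prescribed, arbitrarily slow, rate. We also prove that $\ell_2$ and the whole space are, up to isomorphism, the only infinite-dimensional complemented subspaces of $(\bigoplus_{n=1}^\infty\ell_p^n)_{\ell_2}$ with an unconditional basis. So the new subspaces, which are complemented in a classical space with a greedy basis, have almost greedy bases but no unconditional basis.
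\end{abstract}
\maketitle

\section{Introduction}\noindent
To decide which kinds of bases a classical Banach space has, one usually needs to know its complemented subspaces. For the simplest spaces these are known completely. Pe{\l}czy\'nski \cite{Pel} proved that every infinite-dimensional complemented subspace of $\ell_p$ is isomorphic to $\ell_p$, and Edelstein and Wojtaszczyk \cite{EW} proved that those of $\ell_p\oplus\ell_q$ are $\ell_p$, $\ell_q$ and $\ell_p\oplus\ell_q$. Next in order of complexity come the spaces
\begin{equation}\label{eq:spaces}
Z_{p,q}=\ell_q(\ell_p) \quad\text{and}\quad B_{p,q}=\Big(\bigoplus_{n=1}^\infty \ell_p^n\Big)_q ,
\end{equation}
which are the sequence space models of the Besov spaces over Euclidean spaces and over the unit interval, respectively.

The greedy-like bases of these spaces have been studied in depth. If $1<p,q<\infty$ and $p\neq q$, then $B_{p,q}$ has a greedy basis \cite{DFOS}, $Z_{p,q}$ does not \cite{Sch2}, and both have almost greedy bases \cite{DKK}. Albiac, Ansorena, Bello and Wojtaszczyk \cite{AABW} extended the last result to $0<p<1$ and determined the possible fundamental functions. The almost greedy bases in \cite{DKK,AABW} are built on a complemented symmetric subspace, and the obstruction in \cite{Sch2} comes from an analysis of complemented unconditional sequences. Much less is known about the complemented subspaces themselves. The visible infinite-dimensional ones in $Z_{p,q}$ are
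\begin{equation}\label{eq:list}
\ell_p,\quad \ell_q,\quad \ell_p\oplus\ell_q,\quad B_{p,q},\quad \ell_p\oplus B_{p,q},\quad Z_{p,q},
\end{equation}
and the natural problem is whether this list is complete. When the inner exponent is $2$ it is. This was proved by Schechtman \cite{Sch1} for subspaces with an unconditional basis, and by Odell \cite{Odell} in general.

\begin{theorem}[\cite{Odell}]\label{thm:odell}
Let $1<q<\infty$. Every infinite-dimensional complemented subspace of $\ell_q(\ell_2)$ is isomorphic to $\ell_2$, $\ell_q$, $\ell_2\oplus\ell_q$ or $\ell_q(\ell_2)$.
\end{theorem}

Bourgain, Casazza, Lindenstrauss and Tzafriri \cite{BCLT} obtained classifications of the same kind for some nonreflexive members of the family. To our knowledge, no complemented subspace of a space $Z_{p,q}$ outside \eqref{eq:list} was known.

We show that the answer changes completely when the two exponents in Theorem~\ref{thm:odell} are interchanged. Let $1<p<\infty$, $p\neq2$. Then \emph{$B_{p,2}$ has a continuum of complemented subspaces, none of which embeds into another} (Theorem~\ref{thm:continuum}). They are told apart by the numbers
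\[
d_k(\XX)=\sup\{d(F,\ell_2^k)\colon F\subseteq\XX,\ \dim F=k\},
\]
where $d$ is the Banach--Mazur distance. For every unbounded concave increasing function $\varphi$ we find a complemented subspace $\XX$ with
\[
d_k(\XX)\approx \varphi^{1/3}(\log k), \quad k\ge 2.
\]
In the other direction, \emph{an infinite-dimensional complemented subspace of $B_{p,2}$ with an unconditional basis is isomorphic to $\ell_2$ or to $B_{p,2}$} (Theorem~\ref{thm:unc}). So none of the new spaces has an unconditional basis. Our method needs the outer exponent to be $2$, and we do not settle the problem for $q\neq2$.

Whether a complemented subspace of a space with an unconditional basis must have an unconditional basis is an old question (see \cite[\S1.d]{LT1}). We recall, without having been able to check the source, that a negative answer was announced in 2026 by Acuaviva for a specially built sum $(\bigoplus_j\ell_{p_j}^{N_j})_2$ with $p_j\to2$. We claim no priority for that general question. The point here is the structure of the classical spaces \eqref{eq:spaces}.

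Section~\ref{sec:method} contains the construction of the projections. Its blocks are spaces whose norm behaves like that of $\ell_2$ on vectors with small support, like that of $\ell_p$ on vectors with support of intermediate size, and like that of $\ell_2$ again on vectors with large support. Sliding the intermediate range downwards defines a contraction $S$. High powers of $S$ erase the $\ell_p$-behavior of any given number of vectors, but they do not change the ratio between the norms of very small and very large supports. Our projections are matrices of polynomials in $S$ in which the low powers carry appreciable weight only on the blocks that are nearly Euclidean.

Several ingredients are borrowed. The blocks come from Rosenthal's spaces \cite{Ros}. The polynomials form a discrete Calder\'on reproducing formula with one-sided kernels, of the kind used by Rychkov \cite{Ryc}. The idea that a triangular idempotent can differ greatly from its diagonal goes back to Larson's work on nest algebras \cite{Lar}. The growth of $d_k$ is the invariant used in the study of spaces close to Hilbert space (see \cite{JS}).

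In Section~\ref{sec:estimates} we compute the cotype $2$ constants of the ranges of these projections, and in Section~\ref{sec:main} we assemble the examples. Section~\ref{sec:bases} determines which complemented subspaces of $B_{p,2}$ have unconditional or greedy bases.

\subsection{Terminology.} Scalars are real, and we follow the notation of \cite{AK,LT1,LT2}. We write $p'$ for the conjugate exponent of $p$, $(e_n)$ for the unit vectors, $(\varepsilon_n)$ for independent random signs, and $\Ex$ for expectation.

We say that $\XX$ \emph{$C$-factors through} $\YY$ if there are operators $T\colon\XX\to\YY$ and $R\colon\YY\to\XX$ with $RT=\Id_\XX$ and $\norm{T}\norm{R}\le C$. The space $\ell_2(B_{p,2})$ is isometric to a $1$-complemented subspace of $B_{p,2}$. Therefore
\begin{equation}\label{eq:sums}
\text{if each $\XX_i$ $C$-factors through $B_{p,2}$, then so does $\Big(\bigoplus_i\XX_i\Big)_2$.}
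\end{equation}

The \emph{cotype $2$ constant of $\XX$ on $k$ vectors}, $C_2(\XX,k)$, is the least $C$ such that
\[
\sum_{l=1}^k\norm{x_l}^2\le C^2\Ex\Big\lVert\sum_{l=1}^k\varepsilon_lx_l\Big\rVert^2, \quad x_l\in\XX.
\]
The type $2$ constant $T_2(\XX,k)$ is defined by the reverse inequality. The cotype constant of an $\ell_2$-sum is the supremum of those of its summands.

In every Banach lattice we have
\begin{equation}\label{eq:khin}
\Big\lVert\Big(\sum_l\abs{x_l}^2\Big)^{1/2}\Big\rVert\le\sqrt2\,\Ex\Big\lVert\sum_l\varepsilon_lx_l\Big\rVert .
\end{equation}
In $B_{p,2}$, $p<\infty$, the reverse inequality holds with a constant depending on $p$ (see \cite[Theorem 1.d.6]{LT2}). We also use Rosenthal's inequality \cite{Ros}: if $r\ge1$ and $(Y_n)$ are independent nonnegative random variables, then
\begin{equation}\label{eq:ros}
\Ex\Big(\sum_nY_n\Big)^r\le C_r\Big(\sum_n\Ex Y_n^r+\Big(\sum_n\Ex Y_n\Big)^r\Big).
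\end{equation}
For $1\le r\le2$ we can take $C_r=1$. To see this, put $Y=\sum_nY_n$, write $Y^r\le\sum_nY_n(Y_n^{r-1}+(Y-Y_n)^{r-1})$, and use independence and Jensen's inequality.

\section{A method for building projections on $B_{p,2}$}\label{sec:method}\noindent
In this section and the next one we fix $2<p<\infty$ and put
\[
\gamma=\frac12-\frac1p .
\]
The constants implicit in $\lesssim$ and $\approx$ depend only on $p$.

\subsection{The blocks} Given $N\in\NN$, $m\ge1$ and $0<\delta\le1$, we define two norms on $\RR^N$ by
\begin{align*}
\kappa_m(a)^2&=\inf\{\norm{b}_2^2+m^{2\gamma}\norm{c}_p^2\colon a=b+c\},\\
\norm{a}_{m,\delta}^2&=\kappa_m(a)^2+\delta^2\norm{a}_2^2 .
\end{align*}
Both are lattice norms, and both are nondecreasing in $m$. We have $\kappa_m(a)\le\min\{\norm{a}_2,m^\gamma\norm{a}_p\}$. The dual norm of $\kappa_m$ is
\begin{equation}\label{eq:dual}
\kappa_m^*(b)=\big(\norm{b}_2^2+m^{-2\gamma}\norm{b}_{p'}^2\big)^{1/2}.
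\end{equation}
In particular, $\kappa_m(e_n)^2\ge1/2$.

\begin{lemma}\label{lem:blocks}
The space $(\RR^N,\norm{\cdot}_{m,\delta})$ $C$-factors through $B_{p,2}$, where $C$ depends only on $p$.
\end{lemma}

\begin{proof}
Let $\VV$ be $\RR^N$ with the norm $(\norm{a}_p^2+\delta^2\norm{a}_2^2)^{1/2}$. By Rosenthal's theorem \cite[Theorem 4]{Ros}, $\VV$ is uniformly isomorphic to the span in $L_p$ of $N$ independent symmetric three-valued random variables, and this span is uniformly complemented. These variables live on a finite probability space. So $\VV$ factors through a finite-dimensional $\ell_p$-space with a constant depending only on $p$.

Let $(\xi_n)_{n=1}^N$ be independent $\{0,1\}$-valued variables with mean $1/m$, defined on a finite probability space $\Omega$. By \eqref{eq:sums}, it suffices to factor our space through $L_2(\Omega;\VV)$. Define
\[
Ta=\sqrt m\,(a_n\xi_n)_{n=1}^N, \qquad Rf=\sqrt m\,\big(\Ex(\xi_nf_n)\big)_{n=1}^N .
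\]
Then $RT=\Id$, and
\[
\Ex\norm{Ta}_2^2=\norm{a}_2^2, \qquad \norm{Rf}_2^2\le\Ex\norm{f}_2^2 .
\]
If $a=b+c$, then
\[
\big(\Ex\norm{Ta}_p^2\big)^{1/2}\le\big(\Ex\norm{Tb}_2^2\big)^{1/2}+\big(\Ex\norm{Tc}_p^p\big)^{1/p}=\norm{b}_2+m^\gamma\norm{c}_p .
\]
Hence $\norm{T}\le\sqrt2$.

Now apply \eqref{eq:ros} with $r=2/p'\in(1,2)$ and $Y_n=\abs{b_n}^{p'}\xi_n$. Since $1-r=-2\gamma$, we get
\[
\Ex\norm{Tb}_{p'}^2\le\norm{b}_2^2+m^{-2\gamma}\norm{b}_{p'}^2=\kappa_m^*(b)^2 .
\]
As $\langle Rf,b\rangle=\Ex\langle f,Tb\rangle$, it follows that $\kappa_m(Rf)^2\le\Ex\norm{f}_p^2$. Hence $\norm{R}\le1$.
\end{proof}

The next lemma says that, on $k$ vectors, $\kappa_m$ is $2$-concave if we allow $m$ to be multiplied by $k$.

\begin{lemma}\label{lem:concave}
Let $a^1,\dots,a^k\in\RR^N$ and $\sigma=(\sum_l\abs{a^l}^2)^{1/2}$. Then
\[
\sum_{l=1}^k\kappa_m(a^l)^2\le\kappa_{km}(\sigma)^2 .
\]
\end{lemma}

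\begin{proof}
Suppose that $\sigma=b+c$. Put $b^l=ba^l/\sigma$ and $c^l=ca^l/\sigma$ coordinatewise, with $0/0=0$. Then $a^l=b^l+c^l$ and $\sum_l\norm{b^l}_2^2\le\norm{b}_2^2$. Since $p>2$, we also have $\sum_l\abs{c^l}^p\le\abs{c}^p$. By H\"older's inequality,
\[
\sum_{l=1}^k\norm{c^l}_p^2\le k^{2\gamma}\Big(\sum_{l=1}^k\norm{c^l}_p^p\Big)^{2/p}\le k^{2\gamma}\norm{c}_p^2 .
\]
Taking the infimum over $b$ and $c$ finishes the proof.
\end{proof}

\subsection{The shift} Let $H\in\NN$, and let $\WW=(\RR^N)^H$ be the space of all families $f=(f_s)_{s=1}^H$ in $\RR^N$. We denote its Euclidean norm by $\norm{\cdot}_{\rm e}$. For each integer $j\ge0$ we consider the lattice norm
\[
\norm{f}_{(j)}=\Big(\sum_{s=1}^H\norm{f_s}_{2^s,2^{-j}}^2\Big)^{1/2}.
\]
Let $S$ be the backward shift on $\WW$, that is, $(Sf)_s=f_{s+1}$, where $f_s=0$ for $s>H$.

\begin{lemma}\label{lem:shift}
Let $i,j,n\ge0$ be integers, let $f,f^1,\dots,f^k\in\WW$, and put $\sigma=(\sum_l\abs{f^l}^2)^{1/2}$. Then:
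\begin{enumerate}[label=(\roman*),leftmargin=*,widest=iii]
\item\label{sh:1} $\norm{f}_{(j)}\le2^{\abs{i-j}}\norm{f}_{(i)}$.
\item\label{sh:2} $\norm{Sf}_{(j)}\le\norm{f}_{(j)}$.
\item\label{sh:3} $(\sum_l\norm{S^nf^l}_{(j)}^2)^{1/2}\le2^{j+1}\norm{\sigma}_{(j)}$.
\item\label{sh:4} If $2^n\ge k$, then $(\sum_l\norm{S^nf^l}_{(j)}^2)^{1/2}\le\norm{\sigma}_{(j)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \ref{sh:1} is clear, and \ref{sh:2} holds because $\kappa_m$ is nondecreasing in $m$. Part \ref{sh:3} follows from \ref{sh:2} and the inequalities
\[
2^{-j}\norm{f}_{\rm e}\le\norm{f}_{(j)}\le2\norm{f}_{\rm e}.
\]
If $2^n\ge k$, Lemma~\ref{lem:concave} gives
\[
\sum_{l=1}^k\kappa_{2^s}(f^l_{s+n})^2\le\kappa_{2^{s+n}}(\sigma_{s+n})^2 .
\]
We also have $\sum_l\norm{f^l_{s+n}}_2^2=\norm{\sigma_{s+n}}_2^2$. Summing over $s$ we obtain \ref{sh:4}.
\end{proof}

\subsection{Polynomials in the shift} The projections will depend on a sequence that sets the rate at which we move through the norms $\norm{\cdot}_{(j)}$.

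\begin{definition}
A sequence of integers $(L_j)_{j=0}^\infty$ is \emph{admissible} if $L_0=1$ and $L_{j+1}\ge8L_j$ for all $j$. Its \emph{counting function} is
\[
\nu(k)=\max\{j\colon L_j\le\lceil\log_2k\rceil\}, \quad k\ge2.
\]
\end{definition}

Fix an admissible sequence and an integer $J\ge0$. Put $\alpha_{J+1}=0$, and for $0\le j\le J$ define the polynomials
\begin{align*}
\alpha_j(z)&=\frac1{L_j}\sum_{n=0}^{L_j-1}z^n,\\
\phi_j&=\alpha_j-\alpha_{j+1},\\
\psi_j&=3(\alpha_j+\alpha_{j+1})-2(\alpha_j^2+\alpha_j\alpha_{j+1}+\alpha_{j+1}^2).
\end{align*}
For $0\le i,j\le J$ we write
\[
\phi_j(z)\psi_i(z)=\sum_{n\ge0}c^{j,i}_nz^n .
\]

\begin{lemma}\label{lem:poly}
We have $\sum_{j=0}^J\psi_j\phi_j=1$. Moreover, for $0\le i,j\le J$ and $k\ge2$,
\begin{align}
\sum_{n\ge0}\abs{c^{j,i}_n}&\lesssim8^{-\abs{i-j}},\label{eq:all}\\
2^j\sum_{n<\log_2k}\abs{c^{j,i}_n}&\lesssim2^{\nu(k)}\,4^{-\abs{i-j}}.\label{eq:low}
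\end{align}
\end{lemma}

\begin{proof}
If $\beta(x)=3x^2-2x^3$, then $\psi_j\phi_j=\beta(\alpha_j)-\beta(\alpha_{j+1})$. So the sum telescopes to $\beta(1)-\beta(0)=1$.

Let $\norm{u}_1$ and $\norm{u}_\infty$ be the norms of the coefficient sequence of a polynomial $u$. We have $\norm{uv}_1\le\norm{u}_1\norm{v}_1$ and $\norm{uv}_\infty\le\norm{u}_\infty\norm{v}_1$. Also, $\norm{\alpha_j}_1=1$, $\norm{\alpha_j}_\infty=1/L_j$ and $\norm{(1-z)\alpha_j}_1=2/L_j$ for $j\le J$. Hence, if $u_j$ is either $\phi_j$ or $\psi_j$,
\[
\norm{u_j}_1\le12,\qquad \norm{u_j}_\infty\le\frac{12}{L_j},\qquad \norm{(1-z)u_j}_1\le\frac{24}{L_j}.
\]
If $j<J$, then $u_j(1)=0$ and the degree of $u_j$ is less than $2L_{j+1}$. In this case $u_j=(1-z)v_j$, with $\norm{v_j}_1\le24L_{j+1}$.

Suppose that $i\neq j$. In the product $\phi_j\psi_i$ we move the factor $1-z$ from the polynomial with the smaller index to the other one. This gives
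\[
\norm{\phi_j\psi_i}_1\le24^2\,\frac{L_{\min\{i,j\}+1}}{L_{\max\{i,j\}}}\le24^2\cdot8^{1-\abs{i-j}} .
\]
Since $\norm{\phi_j\psi_j}_1\le144$, inequality \eqref{eq:all} is proved.

Put $\nu=\nu(k)$. If $j\le\nu$, then \eqref{eq:low} follows from \eqref{eq:all}. If $j>\nu$, we use that $\lceil\log_2k\rceil<L_{\nu+1}$ and $\norm{\phi_j\psi_i}_\infty\le144/L_j$ to obtain
\[
\sum_{n<\log_2k}\abs{c_n^{j,i}}\lesssim\frac{L_{\nu+1}}{L_j}\le8^{\nu+1-j}.
\]
The geometric mean of this bound and \eqref{eq:all}, with weights $1/3$ and $2/3$ respectively, is a constant multiple of $2^{\nu-j}4^{-\abs{i-j}}$.
\end{proof}

We now fix the two dimensions by setting
\begin{equation}\label{eq:dims}
H=2L_J,\qquad N=N_J=\big\lceil2^{H+J/\gamma}\big\rceil .
\end{equation}
Let
\[
\YY_J=\Big(\bigoplus_{j=0}^J(\WW,\norm{\cdot}_{(j)})\Big)_2 ,
\]
and define $\Phi\colon\WW\to\YY_J$ and $\Psi\colon\YY_J\to\WW$ by
\[
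\Phi f=(\phi_j(S)f)_{j=0}^J,\qquad \Psi\big((g_i)_{i=0}^J\big)=\sum_{i=0}^J\psi_i(S)g_i .
\]
By Lemma~\ref{lem:poly}, $\Psi\Phi=\Id_\WW$. So $P=\Phi\Psi$ is a projection of $\YY_J$ onto
\[
\XX_J=\Phi(\WW).
\]

\begin{theorem}\label{thm:projection}
We have $\norm{P}\lesssim1$. Consequently, $\XX_J$ $C$-factors through $B_{p,2}$, where $C$ depends only on $p$. Besides, $\XX_J$ has a $1$-unconditional decomposition into Euclidean spaces.
\end{theorem}

\begin{proof}
For $g=(g_i)_{i=0}^J\in\YY_J$ we have
\begin{equation}\label{eq:P}
(Pg)_j=\sum_{i=0}^J\sum_{n\ge0}c_n^{j,i}S^ng_i .
\end{equation}
By \eqref{eq:all} and parts \ref{sh:1} and \ref{sh:2} of Lemma~\ref{lem:shift},
\[
\norm{(Pg)_j}_{(j)}\lesssim\sum_{i=0}^J4^{-\abs{i-j}}\norm{g_i}_{(i)} .
\]
Convolution with a summable sequence is bounded on $\ell_2$, so $\norm{P}\lesssim1$. The space $\YY_J$ is an $\ell_2$-sum of spaces of the kind considered in Lemma~\ref{lem:blocks}, and the second assertion follows from \eqref{eq:sums}.

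For $1\le n\le N$, let $\WW_n$ consist of those $f\in\WW$ such that every $f_s$ is a multiple of $e_n$. These subspaces are invariant under $S$. For each norm $\norm{\cdot}_{(j)}$ they are Euclidean and form a $1$-unconditional decomposition of $\WW$. Hence $(\Phi(\WW_n))_{n=1}^N$ is the required decomposition of $\XX_J$.
\end{proof}

\section{Estimates for the cotype constants of the ranges}\label{sec:estimates}\noindent
The space $\YY_J$ contains copies of $\ell_p^k$ with $k\to\infty$ as $J\to\infty$. We first show that these are not inherited by $\XX_J$, since its cotype constants obey a bound that grows slowly with $k$ and does not depend on $J$.

\begin{proposition}\label{prop:upper}
$C_2(\XX_J,k)\lesssim2^{\nu(k)}$ for all $J\ge0$ and $k\ge2$.
\end{proposition}

\begin{proof}
Let $g^1,\dots,g^k\in\XX_J$, and let $\sigma=(\sigma_i)_{i=0}^J\in\YY_J$ be their square function, so that $\sigma_i=(\sum_l\abs{g^l_i}^2)^{1/2}$. Since $g^l=Pg^l$, formula \eqref{eq:P} and Minkowski's inequality give
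\[
\Big(\sum_{l=1}^k\norm{g^l_j}_{(j)}^2\Big)^{1/2}\le\sum_{i=0}^J\sum_{n\ge0}\abs{c_n^{j,i}}\Big(\sum_{l=1}^k\norm{S^ng_i^l}_{(j)}^2\Big)^{1/2}.
\]
We apply Lemma~\ref{lem:shift}\ref{sh:3} to the terms with $n<\log_2k$, and Lemma~\ref{lem:shift}\ref{sh:4} to the others. By Lemma~\ref{lem:poly} and Lemma~\ref{lem:shift}\ref{sh:1}, the right-hand side is then at most
\begin{multline*}
\sum_{i=0}^J\Big(2^{j+1}\sum_{n<\log_2k}\abs{c_n^{j,i}}+\sum_{n\ge\log_2k}\abs{c_n^{j,i}}\Big)\norm{\sigma_i}_{(j)}\\
\lesssim2^{\nu(k)}\sum_{i=0}^J2^{-\abs{i-j}}\norm{\sigma_i}_{(i)} .
\end{multline*}
Taking the $\ell_2$-norm in $j$ we obtain
\[
\Big(\sum_{l=1}^k\norm{g^l}^2\Big)^{1/2}\lesssim2^{\nu(k)}\norm{\sigma}_{\YY_J}.
\]
Inequality \eqref{eq:khin} completes the proof.
\end{proof}

Even so, the spaces $\XX_J$ are far from being Euclidean. The reason is that constant families are almost fixed by $S$, and so $\Phi$ sends them mainly to the last summand of $\YY_J$.

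\begin{proposition}\label{prop:lower}
$C_2(\XX_J,N_J)\ge2^J/7$ for all $J\ge0$.
\end{proposition}

\begin{proof}
Given $a\in\RR^N$, let $\overline a=(a,\dots,a)\in\WW$. For $0\le j\le J$,
\[
(\alpha_j(S)\overline a)_s=\min\Big\{1,\frac{H-s+1}{L_j}\Big\}\,a .
\]
Therefore $(\phi_j(S)\overline a)_s=\eta_j(s)\,a$, where the numbers $\eta_j(s)\in[0,1]$ do not depend on $a$ and satisfy the following.
\begin{itemize}[leftmargin=*]
\item If $j<J$, then $\eta_j(s)\neq0$ for at most $L_{j+1}$ values of $s$.
\item $\eta_J(s)=1$ for $1\le s\le L_J$.
\end{itemize}
The second property and the inequality $\kappa_m(e_n)^2\ge1/2$ yield
\begin{equation}\label{eq:single}
\norm{\Phi\overline{e_n}}^2\ge L_J/2,\quad 1\le n\le N.
\end{equation}

Let $a=\sum_{n=1}^N\varepsilon_ne_n$ for any choice of signs. By \eqref{eq:dims},
\[
\kappa_{2^s}(a)^2\le2^{2\gamma H}N^{2/p}=(2^H/N)^{2\gamma}N\le4^{-J}N,\quad 1\le s\le H.
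\]
So $\norm{a}_{2^s,2^{-j}}^2\le2\cdot4^{-j}N$ for $j\le J$. Since $L_{j+1}\le8^{j+1-J}L_J$ for $j<J$,
\begin{equation}\label{eq:many}
\Big\lVert\sum_{n=1}^N\varepsilon_n\Phi\overline{e_n}\Big\rVert^2\le2N\Big(\sum_{j<J}4^{-j}L_{j+1}+4^{-J}H\Big)\le20\cdot4^{-J}NL_J .
\end{equation}
Comparing \eqref{eq:single} with \eqref{eq:many} gives $C_2(\XX_J,N)^2\ge4^J/40$.
\end{proof}

To pass from cotype constants to distances we use a combination of well-known results.

\begin{lemma}\label{lem:dk}
If a Banach space $\XX$ has type $2$, then
\[
d_k(\XX)\approx d_k(\XX^*)\approx C_2(\XX,k), \quad k\in\NN,
\]
with constants depending only on the type $2$ constant of $\XX$.
\end{lemma}

\begin{proof}
Let $\YY$ be $\XX$ or $\XX^*$. Both spaces have finite cotype, so Rademacher and Gaussian averages are comparable in $\YY$ \cite{MP}. By Kwapie\'n's theorem \cite{Kwa}, the distance from a space to a Hilbert space is at most the product of its Gaussian type $2$ and cotype $2$ constants. By Tomczak-Jaegermann's theorem \cite{TJ}, in a $k$-dimensional space these constants can be computed on $k$ vectors, up to a universal factor. Together with the parallelogram law, this gives
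\[
\max\{T_2(\YY,k),C_2(\YY,k)\}\le d_k(\YY)\lesssim T_2(\YY,k)\,C_2(\YY,k).
\]
The constants $T_2(\XX,k)$ and $C_2(\XX^*,k)$ are bounded. Since $\XX$ is $K$-convex \cite{Pis}, we also have $T_2(\XX^*,k)\approx C_2(\XX,k)$.
\end{proof}

\section{Besov spaces with a continuum of complemented subspaces}\label{sec:main}\noindent
We can now put the finite-dimensional pieces together. The following theorem is the main result of the paper.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$, $p\neq2$, and let $(L_j)_{j=0}^\infty$ be an admissible sequence with counting function $\nu$. There is a complemented subspace $\XX$ of $B_{p,2}$ with the following properties:
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=ii]
\item\label{main:1} $d_k(\XX)\approx2^{\nu(k)}$ for $k\ge2$.
\item\label{main:2} $\XX$ has a Schauder basis and contains a complemented copy of $\ell_2$.
\end{enumerate}
The norm of the projection is bounded by a constant that depends only on $p$.
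\end{theorem}

\begin{proof}
Suppose first that $p>2$, and put $\XX=(\bigoplus_{J=0}^\infty\XX_J)_2$. By Theorem~\ref{thm:projection} and \eqref{eq:sums}, $\XX$ $C$-factors through $B_{p,2}$ with $C$ depending only on $p$. So we may regard $\XX$ as a complemented subspace of $B_{p,2}$. In particular, $\XX$ is reflexive and has type $2$.

By Proposition~\ref{prop:upper}, $C_2(\XX,k)\lesssim2^{\nu(k)}$. For the reverse inequality, pick $j_0\in\NN$ with $8^{j_0}\ge4+1/\gamma$. Since $C_2(\XX,k)\ge1$, we may assume that $J:=\nu(k)-j_0\ge0$. Using that $J\le L_J$ we get
\[
\log_2k\ge L_{\nu(k)}-1\ge(4+1/\gamma)L_J-1\ge2L_J+J/\gamma+1 .
\]
Hence $k\ge N_J$, and Proposition~\ref{prop:lower} gives $C_2(\XX,k)\ge2^J/7\gtrsim2^{\nu(k)}$. Now \ref{main:1} follows from Lemma~\ref{lem:dk}.

By Theorem~\ref{thm:projection}, $\XX$ has an unconditional decomposition into finite-dimensional Euclidean spaces. Concatenating orthonormal bases of these spaces yields a Schauder basis of $\XX$. Choosing a norm-one vector in each $\XX_J$ yields a complemented copy of $\ell_2$. So \ref{main:2} holds.

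If $p<2$, we take the dual of the space just built for $p'$. It is isomorphic to a complemented subspace of $B_{p,2}$. It satisfies \ref{main:1} by Lemma~\ref{lem:dk}, and \ref{main:2} by reflexivity.
\end{proof}

Since $L_j\ge8^j$, all these spaces satisfy
\begin{equation}\label{eq:between}
\lim_kd_k(\XX)=\infty \quad\text{and}\quad d_k(\XX)\lesssim(\log k)^{1/3},\quad k\ge2 .
\end{equation}
Every space in the list \eqref{eq:list} with $q=2$ either is a Hilbert space or contains $\ell_p^k$ for all $k$, and $d(\ell_p^k,\ell_2^k)=k^{\abs{1/2-1/p}}$. So $\XX$ is isomorphic to none of them. By varying the admissible sequence we obtain much more.

\begin{theorem}\label{thm:continuum}
Let $1<p<\infty$, $p\neq2$.
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=ii]
\item\label{cont:1} For every unbounded concave increasing function $\varphi\colon[0,\infty)\to[0,\infty)$ there is a complemented subspace $\XX$ of $B_{p,2}$ with
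\[
d_k(\XX)\approx\varphi^{1/3}(\log k),\quad k\ge2.
\]
\item\label{cont:2} There is a continuum of complemented subspaces of $B_{p,2}$, none of which is isomorphic to a subspace of another.
\end{enumerate}
In both cases the subspaces are among those provided by Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
To prove \ref{cont:1}, put $L_0=1$ and let $L_{j+1}$ be the least integer such that $\varphi(L_{j+1})\ge8\varphi(L_j)$. Since $\varphi(t)/t$ is nonincreasing, the sequence is admissible, and
\[
\varphi(L_{j+1})\le\frac{L_{j+1}}{L_{j+1}-1}\,\varphi(L_{j+1}-1)\le\frac{8\varphi(L_j)}{1-8^{-j-1}} .
\]
Hence $\varphi(L_j)\approx8^j$. It follows that $8^{\nu(k)}\approx\varphi(\lceil\log_2k\rceil)\approx\varphi(\log k)$.

To prove \ref{cont:2}, split $\NN$ into the intervals $(n^2-n,n^2+n]$, $n\in\NN$. Given $M\subseteq\NN$, let $I_M$ consist of the first half of the $n$th interval for each $n\in M$, together with the second half of the $n$th interval for each $n\notin M$. The increasing enumeration of $\{1\}\cup\{8^i\colon i\in I_M\}$ is admissible. Let $\nu_M$ be its counting function, and let $\XX^M$ be the space given by Theorem~\ref{thm:main}.

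If $n\in M\setminus M'$ and $\log_2k=8^{n^2}$, then $\nu_M(k)-\nu_{M'}(k)=n$. So, if $M\setminus M'$ is infinite, the ratio $d_k(\XX^M)/d_k(\XX^{M'})$ is unbounded, and $\XX^M$ does not embed into $\XX^{M'}$. It remains to let $M$ run over a continuum of infinite subsets of $\NN$ with pairwise finite intersections.
\end{proof}

\section{Unconditional and greedy-like bases of complemented subspaces}\label{sec:bases}\noindent
We now show that the behavior \eqref{eq:between} is impossible for a complemented subspace with an unconditional basis. The key step is a finite-dimensional dichotomy. Replacing a complemented unconditional sequence by its square function is a classical device, used for these spaces in \cite{Sch2}. The truncation inequality \eqref{eq:prune} below is a version of \cite[Lemma 3.1]{CK}.

\begin{proposition}\label{prop:dichotomy}
Let $2<p<\infty$ and $K\ge1$. There is a constant $C$ such that for every $k\in\NN$ there is $D$ with the following property. Suppose that $\UU=(\RR^N,\norm{\cdot})$ $K$-factors through $B_{p,2}$, that its unit vector basis is normalized and $1$-unconditional, and that $\norm{a}_2>D\norm{a}$ for some $a\in\UU$. Then $\ell_p^k$ $C$-factors through $\UU$.
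\end{proposition}

\begin{proof}
The constants in this proof depend only on $p$ and $K$. We may assume that $k\ge2$. It suffices to factor $\ell_p^{k'}$ through $\UU$ for some $k'\gtrsim k$, since we can then start from a larger value of $k$.

\medskip\noindent\textbf{Step 1: Square functions.}
Pick $T\colon\UU\to B_{p,2}$ and $R\colon B_{p,2}\to\UU$ with $RT=\Id$, $\norm{T}\le K$ and $\norm{R}\le1$. Put $u_n=Te_n$, $u_n^*=R^*e_n^*$ and $r=p/2$. We write $u(\omega)$ for the component of $u$ in the summand of index $\omega\in\NN$. Set
\[
h_n=u_n^2,\qquad w_n(\omega)=\norm{h_n(\omega)}_r,\qquad \mu_n(\omega)=\langle\abs{u_n(\omega)},\abs{u_n^*(\omega)}\rangle .
\]
We regard $w_n$ and $\mu_n$ as measures on $\NN$. Then $w_n(\NN)\le K^2$ and $\mu_n(\NN)\ge1$. Since $\norm{u_n^*}\le1$, the Cauchy--Schwarz inequality gives $\mu_n(G)^2\le w_n(G)$ for all $G\subseteq\NN$.

By unconditionality, \eqref{eq:khin} and its reverse, the lattice norm
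\[
\norm{a}_\circ=\Big\lVert\Big(\sum_na_n^2u_n^2\Big)^{1/2}\Big\rVert_{B_{p,2}}
\]
satisfies $\norm{a}_\circ\approx\norm{a}$. It is $p$-concave with constant one, because it is the norm of a sublattice of $\ell_2(\ell_p(\ell_2))$. For $c\in[0,\infty)^N$ put
\[
M(c)=\lVert c^{1/2}\rVert_\circ^2=\sum_\omega\Big\lVert\sum_nc_nh_n(\omega)\Big\rVert_r .
\]

Suppose that $G_n\subseteq\NN$ and $\mu_n(G_n)\ge1/2$ for all $n$. For $b\in\UU^*$ we have
\[
\frac12\sum_nc_n^{1/2}\abs{b_n}\le\Big\langle\Big(\sum_nc_n\chi_{G_n}u_n^2\Big)^{1/2},\Big(\sum_nb_n^2(u_n^*)^2\Big)^{1/2}\Big\rangle .
\]
By \eqref{eq:khin}, the second factor has norm at most $\sqrt2\norm{b}_{\UU^*}$. Hence
\begin{equation}\label{eq:prune}
M(c)\lesssim\sum_\omega\Big\lVert\sum_nc_n\chi_{G_n}(\omega)h_n(\omega)\Big\rVert_r,\quad c\in[0,\infty)^N .
\end{equation}

\medskip\noindent\textbf{Step 2: A scale for each index.}
If $D$ is large enough, the vector $c=a^2/\norm{a}_2^2$ satisfies $\sum_nc_n=1$ and $M(c)\le1/(8k)$. We fix this $c$ and discard the indices with $c_n=0$. Put
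\[
F(\omega)=\sum_nc_nw_n(\omega),\qquad \theta_n(\omega)=\frac{c_nw_n(\omega)}{F(\omega)},
\]
with $0/0=0$. Then $\sum_\omega F(\omega)\le K^2$ and $\sum_n\theta_n(\omega)\le1$.

Let $t_n$ be a median of $\theta_n$ with respect to $\mu_n$. It is positive, because $\theta_n>0$ on the support of $\mu_n$. The sets
\[
G_n^+=\{\theta_n\ge t_n\}\quad\text{and}\quad G_n^-=\{\theta_n\le t_n\}
\]
have $\mu_n$-measure at least $1/2$. In particular, $w_n(G_n^+)\ge1/4$.

Let $A=\{n\colon t_n\le1/k\}$. Each $\omega$ belongs to $G_n^+$ for at most $k$ indices $n\notin A$, and $c_nw_n(\omega)\le\norm{\sum_ic_ih_i(\omega)}_r$. Therefore
\[
\frac14\sum_{n\notin A}c_n\le\sum_{n\notin A}c_nw_n(G_n^+)\le kM(c)\le\frac18 .
\]
So $\sum_{n\in A}c_n\ge1/2$.

\medskip\noindent\textbf{Step 3: A random coloring.}
Independently for each $n\in A$, we give $n$ each of the colors $1,\dots,k$ with probability $t_n$, and we leave it uncolored with probability $1-kt_n$. Let $c^l$ be the random vector whose $n$th coordinate is $c_n/t_n$ if $n$ has color $l$, and zero otherwise.

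Fix $\omega$ and $l$, and let $A_\omega=\{n\in A\colon\omega\in G_n^+\}$. We have $\sum_{n\in A_\omega}t_n\le1$, and $1-t\ge4^{-t}$ for $0\le t\le1/2$. So, for $n\in A_\omega$, the probability that $n$ is the only index in $A_\omega$ with color $l$ is at least $t_n/4$. These events are disjoint, and consequently
\begin{equation}\label{eq:onecolor}
\Ex M(c^l)\ge\frac14\sum_\omega\sum_{n\in A_\omega}c_nw_n(\omega)=\frac14\sum_{n\in A}c_nw_n(G_n^+)\ge\frac1{32}.
\end{equation}

Let $\xi_n$ be the indicator of the event that $n$ is colored. These variables are independent, and $\Ex\xi_n=kt_n$. Fix $\omega$, and let $A^\omega=\{n\in A\colon\omega\in G_n^-\}$. For $n\in A^\omega$ we have $c_nw_n(\omega)/t_n\le F(\omega)$. Applying Jensen's inequality, and then \eqref{eq:ros} in each coordinate of $\ell_r$, we get
\begin{align*}
\Ex\Big\lVert\sum_{n\in A^\omega}\frac{\xi_nc_n}{t_n}h_n(\omega)\Big\rVert_r
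&\lesssim k\Big\lVert\sum_nc_nh_n(\omega)\Big\rVert_r+\Big(\sum_{n\in A^\omega}kt_n\Big(\frac{c_nw_n(\omega)}{t_n}\Big)^r\Big)^{1/r}\\
&\le k\Big\lVert\sum_nc_nh_n(\omega)\Big\rVert_r+k^{1/r}F(\omega).
\end{align*}
We sum over $\omega$ and use \eqref{eq:prune} with the sets $G_n^-$. This yields
\begin{equation}\label{eq:allcolors}
\Ex M\Big(\sum_{l=1}^kc^l\Big)\lesssim kM(c)+K^2k^{1/r}\lesssim k^{2/p}.
\end{equation}

By \eqref{eq:onecolor} and \eqref{eq:allcolors}, there is a coloring for which $\sum_lc^l\neq0$ and
\[
\sum_{l=1}^kM(c^l)\ge\eta\,k^{1-2/p}M\Big(\sum_{l=1}^kc^l\Big),
\]
where $\eta>0$ depends only on $p$ and $K$. Multiplying the vectors $(c^l)^{1/2}$ by a common scalar, we obtain disjointly supported vectors $x_1,\dots,x_k$ in $\UU$ with
\begin{equation}\label{eq:disjoint}
\Big\lVert\sum_{l=1}^kx_l\Big\rVert_\circ^p=k\quad\text{and}\quad\sum_{l=1}^k\norm{x_l}_\circ^2\ge\eta k .
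\end{equation}

\medskip\noindent\textbf{Step 4: Extraction of $\ell_p$.}
By $p$-concavity, the function $y\mapsto\lVert\sum_ly_l^{1/p}x_l\rVert_\circ^p$ is concave and positively homogeneous on $[0,\infty)^k$. A supporting functional at $(1,\dots,1)$ provides numbers $\lambda_l$ with $\sum_l\lambda_l=k$ and
\[
\Big\lVert\sum_{l=1}^kb_lx_l\Big\rVert_\circ^p\le\sum_{l=1}^k\lambda_l\abs{b_l}^p,\quad b\in\RR^k .
\]
In particular, $\norm{x_l}_\circ^p\le\lambda_l$.

Define $\Lambda$ by $\Lambda^{2/p-1}=\eta/4$. The indices with $\lambda_l>\Lambda$ contribute at most $\eta k/4$ to the second sum in \eqref{eq:disjoint}, and so do the indices with $\norm{x_l}_\circ^2<\eta/4$. Each of the remaining indices contributes at most $\Lambda^{2/p}$. Hence they form a set $I$ with $\abs{I}\gtrsim k$.

The map $b\mapsto\sum_{l\in I}b_lx_l$ from $\ell_p(I)$ into $(\UU,\norm{\cdot}_\circ)$ has norm at most $\Lambda^{1/p}$. For $l\in I$, choose a functional $x_l^*$ supported on $\supp(x_l)$ with $x_l^*(x_l)=1$ and norm at most $2\eta^{-1/2}$. By $p$-concavity again,
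\[
\sum_{l\in I}\abs{x_l^*(x)}^p\lesssim\sum_{l\in I}\norm{x\chi_{\supp(x_l)}}_\circ^p\le\norm{x}_\circ^p,\quad x\in\UU .
\]
So $\ell_p(I)$ factors through $\UU$ with a constant depending only on $p$ and $K$.
\end{proof}

\begin{theorem}\label{thm:unc}
Let $1<p<\infty$. An infinite-dimensional complemented subspace of $B_{p,2}$ with an unconditional basis is isomorphic to $\ell_2$ or to $B_{p,2}$.
\end{theorem}

\begin{proof}
The case $p=2$ is trivial, and by duality we may assume that $p>2$. Let $\Pi$ be a projection of $B_{p,2}$ onto a subspace $\XX\not\simeq\ell_2$ with a normalized unconditional basis $(y_n)_{n=1}^\infty$. Since $\XX$ has type $2$, the basis is dominated by the unit vector basis of $\ell_2$. So no tail of $(y_n)_{n=1}^\infty$ dominates the unit vector basis of $\ell_2$.

We renorm $\XX$ to make the basis $1$-unconditional and apply Proposition~\ref{prop:dichotomy}. We obtain, for each $k$, uniformly bounded operators $T_k\colon\ell_p^k\to\XX$ and $R_k\colon\XX\to\ell_p^k$ with $R_kT_k=\Id$. The range of $T_k$ is contained in $[y_n\colon n\in I_k]$, and $R_k$ depends only on the coordinates in $I_k$. Here $I_k$ is a finite set that can be chosen as far out as we wish.

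Let $\pi_n$ be the projection of $B_{p,2}$ onto its first $n$ summands. By reflexivity, both $(y_n)_{n=1}^\infty$ and the canonical decomposition of $B_{p,2}$ are shrinking. So, for fixed $n$, the norms $\norm{\pi_nT_k}$ and $\norm{R_k\Pi\pi_n}$ are as small as we wish if $I_k$ is far enough out. Once $T_k$ and $R_k$ are fixed, $\norm{T_k-\pi_nT_k}$ and $\norm{R_k\Pi-R_k\Pi\pi_n}$ tend to zero as $n\to\infty$.

We can therefore choose recursively pairwise disjoint sets $I_k$ and integers $0=n_0<n_1<\cdots$ such that the projections $Q_k=\pi_{n_k}-\pi_{n_{k-1}}$ satisfy
\[
\norm{T_k-Q_kT_k}\le2^{-k},\qquad\norm{R_k\Pi-R_k\Pi Q_k}\le2^{-k}.
\]
Then $T((z_k)_k)=\sum_kT_kz_k$ and $Rx=(R_kx)_k$ define bounded operators $T\colon B_{p,2}\to\XX$ and $R\colon\XX\to B_{p,2}$, and $RT=\Id$.

Thus each of $\XX$, $B_{p,2}$ and $\ell_2(B_{p,2})$ is isomorphic to a complemented subspace of the other two. The last one is isomorphic to its own $\ell_2$-sum. By Pe{\l}czy\'nski's decomposition method \cite[Theorem 2.2.3]{AK}, the three spaces are isomorphic.
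\end{proof}

Recall that a basis is greedy if and only if it is unconditional and democratic \cite{KT}. We shall also use the theorem of Dilworth, Kalton and Kutzarova \cite{DKK} that a Banach space with a Schauder basis has an almost greedy basis if it has a complemented subspace of finite cotype with a symmetric basis.

\begin{corollary}\label{cor:greedy}
Let $1<p<\infty$, $p\neq2$.
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=ii]
\item\label{gr:1} An infinite-dimensional complemented subspace of $B_{p,2}$ has a greedy basis if and only if it is isomorphic to $\ell_2$ or to $B_{p,2}$.
\item\label{gr:2} Each space $\XX$ provided by Theorem~\ref{thm:main} has an almost greedy basis but no unconditional basis. Moreover, every complemented subspace of $\XX$ with an unconditional basis is isomorphic to a Hilbert space.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $B_{p,2}$ has a greedy basis \cite{DFOS}, \ref{gr:1} follows from Theorem~\ref{thm:unc}. By \eqref{eq:between}, $\XX$ is not isomorphic to $\ell_2$ and does not contain $B_{p,2}$. So Theorem~\ref{thm:unc} also gives the assertions in \ref{gr:2} about unconditional bases. The existence of an almost greedy basis follows from Theorem~\ref{thm:main}\ref{main:2} and \cite{DKK}.
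\end{proof}

\subsection{Complemented subspaces of the spaces $Z_{p,q}$ and $B_{p,q}$, $1<p,q<\infty$, $p\neq q$.}
We finish with a summary of where the classification problem stands.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Let $p=2$. By Theorem~\ref{thm:odell}, $Z_{2,q}$ has exactly four infinite-dimensional complemented subspaces up to isomorphism. The space $B_{2,q}$ is isomorphic to $\ell_q$ \cite{Pel}, so it has only one.
\item Let $q=2$. By Theorem~\ref{thm:continuum} and Corollary~\ref{cor:greedy}, $B_{p,2}$ has a continuum of mutually non-isomorphic complemented subspaces without an unconditional basis. So does every space with a complemented copy of $B_{p,2}$. This includes $Z_{p,2}$, $L_2(L_p)$, and the Besov function spaces with integrability $p$ and fine index $2$. We do not know whether every infinite-dimensional complemented subspace of $B_{p,2}$ has a Schauder basis.
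\item Let $p\neq2$ and $q\neq2$. We do not know whether the list \eqref{eq:list} is complete. In the blocks of Section~\ref{sec:method}, the behavior on small supports comes from the outer exponent, while the behavior on large supports is Hilbertian. The two agree only when $q=2$, and this is what allows $S$ to slide the intermediate range without changing the norm at either end.
\end{enumerate}

\end{document}
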